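\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\BB}{\mathbb B}
\newcommand{\TT}{\mathbb T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fl}{\mathfrak l}
\newcommand{\bt}{\mathbf t}
\newcommand{\bc}{\mathbf c}
\newcommand{\BdR}{B_{\mathrm{dR}}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Fr}{Fr}

\begin{document}

\title[Heegner points at non-split primes]{The Shimura--Maass operator and a reciprocity law for Heegner points at non-split primes}
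\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/\Q$ be an elliptic curve and $p$ a prime of good ordinary reduction which is inert or ramified in an imaginary quadratic field $K$. We prove that the dual exponentials of the twisted Heegner classes of $E$ are CM values of iterates of the Shimura--Maass operator. We deduce the Bloch--Kato conjecture in analytic rank zero at $p$ for all twists of $E/K$ by anticyclotomic Hecke characters of infinite order. On Mumford curves we show that the same CM values are interpolated by the measure of Bertolini and Darmon.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper connects the Shimura--Maass operator with the $p$-adic Hodge theory of Heegner points when $p$ does not split in the field of complex multiplication, and applies the connection to Selmer groups.

The operator
\[
\delta_k=\frac1{2\pi i}\Bigl(\frac{\partial}{\partial z}+\frac{k}{z-\bar z}\Bigr)
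\]
raises the weight of a modular form by $2$. Shimura \cite{Sh} showed that its iterates $\delta_k^r$ take algebraic values at CM points, up to periods. Let $f$ be the form attached to an elliptic curve $E/\Q$, let $K$ be an imaginary quadratic field, and let $\lambda$ be an anticyclotomic Hecke character of $K$ of infinity type $(j,-j)$, with $j\geq1$. By Waldspurger's formula \cite{Wa}, a $\lambda$-weighted sum of CM values of $\delta_2^{j-1}f$ is essentially a square root of $L(E/K,\lambda,1)$.

If $p$ splits in $K$, the CM points are ordinary and these sums vary $p$-adically. Bertolini, Darmon and Prasanna \cite{BDP} related the resulting $p$-adic $L$-function to logarithms of Heegner points and cycles; see \cite{Br,LZZ} for Shimura curves. Castella and Hsieh \cite{CH} identified it with the image of the Heegner classes under Perrin-Riou's regulator. This gave an \emph{explicit reciprocity law}, expressing the square root of $L(E/K,\lambda,1)$ as the dual exponential of a twisted Heegner class. From it they deduced cases of the Bloch--Kato conjecture.

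If $p$ does not split, the CM points are supersingular. Substitutes for the $p$-adic differential operator were found by Kriz \cite{Kr}, Andreatta--Iovita \cite{AI} and Fan--Wan \cite{FW}, and on Mumford curves by Franc \cite{Fr} and Longo \cite{Lo}. They lead to formulas for logarithms and Abel--Jacobi images. To our knowledge the formula for the dual exponential, which is the one that bounds Selmer groups, has been missing. The method of \cite{CH} does not apply, because twisting by $\lambda$ moves the Hodge--Tate weights at the two embeddings of one local field in opposite directions, and no regulator map of the required kind is known; compare \cite[\S1]{BL}. Related reciprocity laws are proved in \cite{BKNO} for Hecke characters at ramified primes, and in \cite{BS} for another Euler system at split primes.

We now describe our results. Let $p$ be inert or ramified in $K$, and suppose that $E$ has good ordinary reduction at $p$. Let $\alpha$ be the unit root of $X^2-a_pX+p$ and put $V=V_pE$. Let $\chi$ be the $p$-adic avatar of $\lambda$, and $p^m$ the $p$-part of its conductor. Let $\varphi:X_U\to E$ be a parametrization by a Shimura curve with good reduction at $p$. The Heegner points of $p$-power conductor give a class
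\[
\kappa_\chi\in H^1(K,V\otimes\chi^{-1}).
\]
Write $P(\varphi,\lambda)\in\bar\Q$ for the weighted sum of CM values of $\delta_2^{j-1}(\varphi^*\omega_E)$, normalized as in \eqref{P}.

\begin{theorem}\label{A}
With the dual exponential at $p$ normalized as in \S\ref{dualexp},
\[
\exp^*(\kappa_\chi)=\mathcal E_p\cdot\frac{P(\varphi,\lambda)}{(j-1)!},
\qquad
\mathcal E_p=\begin{cases}
\alpha^{-m}&m\geq1,\\
1-\alpha^{-2}&m=0,\ p\text{ inert},\\
1-\lambda(\pi)\alpha^{-1}&m=0,\ p\text{ ramified},
\end{cases}
\]
where $\pi$ is a uniformizer of $K\otimes\Q_p$.
\end{theorem}

The factor $\mathcal E_p$ never vanishes. Combining Theorem \ref{A} with Kolyvagin's method we obtain the main arithmetic result.

\begin{theorem}\label{B}
Let $E/\Q$ be an elliptic curve, $K$ an imaginary quadratic field, and $\lambda$ an anticyclotomic Hecke character of $K$ of infinity type $(j,-j)$ with $j\neq0$. Let $p$ be a prime of good ordinary reduction for $E$ which does not split in $K$. Then
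\[
L(E/K,\lambda,1)\neq0\quad\Longrightarrow\quad H^1_f(K,V\otimes\chi)=H^1_f(K,V\otimes\chi^{-1})=0.
\]
\end{theorem}

There is no Heegner hypothesis, and no condition on the conductor of $\lambda$ or on the Galois image of $E$. The prime $p=2$ is allowed.

The main tool is a local reciprocity law, Theorem \ref{local}, which involves no modular forms. A twisted Heegner class is the integral of a negative power of a period against a measure-valued cocycle. We spread the cocycle over a small disc around the CM point, and write the negative power as a derivative of the logarithm of the period. That logarithm fails to be Galois equivariant by exactly the logarithm of the cyclotomic character, and this defect produces the dual exponential. No Frobenius lift or interpolation is used.

Several ingredients have precedents. Computing dual exponentials with measure-valued cocycles in relative period rings goes back to Kato and Colmez \cite{Ka,Co}, and is also the method of \cite{BS}. The ring of \S\ref{ring} is a simple variant of the Higgs--Tate algebras of \cite{AGT}, and Proposition \ref{acyclic} is of the type used in \cite{Pan1}. We were guided by Pan's theorem \cite{Pan2} that the obstruction to being de Rham in completed cohomology is a differential operator.

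We finally return to Mumford curves. At the end of the introduction of \cite{Lo}, Longo asks for a $p$-adic $L$-function built from the Shimura--Maass operator on these curves. In weight two, the answer turns out to be the measure $\theta$ that Bertolini and Darmon \cite{BD} attached to characters of \emph{finite} order.

\begin{theorem}\label{C}
Let $p$ be inert in $K$, and let $\varphi:X_U\to E$ be a parametrization by a Shimura curve whose quaternion algebra is ramified at $p$, with maximal level at $p$. There is $\Omega_p\in\C_p^\times$ such that
\[
\int\chi^{-1}\,d\theta=-\,\Omega_p^{\,j}\cdot\frac{P(\varphi,\lambda)}{(j-1)!}
\]
for all $j\geq1$ and all $\lambda$ of type $(j,-j)$ whose conductor divides the tame conductor of $\theta$.
\end{theorem}

Supersingular primes of $E$ and forms of higher weight are not treated in this paper.

\section{CM points and de Rham cohomology of Shimura curves}

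Fix embeddings of $\bar\Q$ in $\C$ and in $\bar\Q_p$, and view $K$ inside $\bar\Q$. Throughout, $p$ does not split in $K$. We write $\fp$ for the prime above $p$, and $\cO_p$ for the ring of integers of $K_p=K\otimes\Q_p$. A hat denotes the tensor product with $\hat\Z$.

\subsection{Characters}
We identify a Hecke character of type $(j,-j)$ with its finite part. This is a locally constant character $\lambda:\hat K^\times/\hat\Q^\times\to\bar\Q^\times$ with $\lambda(a)=(\bar a/a)^j$ for $a\in K^\times$. Its avatar
\[
\chi(t)=\lambda(t)\,(t_p/\bar t_p)^j
\]
is trivial on $K^\times$, and takes values in a finite extension $L$ of $K_p$. Let $m\geq0$ be minimal such that $\lambda$ is trivial on $(\Z_p+p^m\cO_p)^\times$. Since $\lambda$ and $\lambda^{-1}$ give the same $L$-function, we assume $j\geq1$.

\subsection{CM points}
Let $\cB$ be an indefinite quaternion algebra over $\Q$ containing $K$, possibly split. Let $\cO_\cB$ be a maximal order with $\cO_p\subseteq\cO_{\cB,p}$. For a small open subgroup $U=U^p\cO_{\cB,p}^\times$ of $\hat\cO_\cB^\times$, let $X_U/\Q$ be the Shimura curve with
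\[
X_U(\C)=\cB^\times\backslash(\C-\R)\times\hat\cB^\times/U\ \cup\ \{\text{cusps}\}.
\]
The point $[z,g]$ classifies the abelian surface $A_{z,g}=\cB_\R/(\cB\cap g\hat\cO_\cB)$, with complex structure determined by $z$, with its right $\cO_\cB$-action and a level structure. The identity of $\cB_\R$ is a quasi-isogeny $A_{z,g}\to A_{z,1}$. Left multiplication by $a\in\cB^\times$ is a quasi-isogeny $A_{z,1}\to A_{az,1}$.

Let $\tau$ be the fixed point of $K^\times$ for which $K$ acts on the holomorphic differentials of $A_{\tau,1}$ through the inclusion $K\subset\bar\Q$. By Shimura's reciprocity law, the points $[\tau,g]$ are defined over $K^{\mathrm{ab}}$ at all levels. We normalize the Artin map so that $t\in\hat K^\times$ sends $[\tau,g]$ to $[\tau,tg]$. This makes $\chi$ a character of $G_K$.

\subsection{The period coordinate}\label{coordinate}
Choose a rank one idempotent $e\in\cB\otimes\bar\Q$. Let $\cL$ be the $e$-part of the first de Rham cohomology of the universal surface. It has rank two, and carries the Gauss--Manin connection and a line $\Fil^1$. Another choice of $e$, over any extension field, gives an isomorphic object. The Hecke correspondences and the quasi-isogenies above identify the formal neighbourhoods of all the points $[\tau,g]$, together with $\cL$. These identifications are defined over $\bar\Q$.

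Choose a $\bar\Q$-basis $\omega,\eta$ of the fibre of $\cL$ at $[\tau,1]$ with $a^*\omega=a\omega$ and $a^*\eta=\bar a\eta$ for $a\in K$. Extend $\omega$ and $\eta$ to horizontal sections, and define the formal function $u$ by
\begin{equation}\label{u}
\Fil^1=\langle\omega-u\eta\rangle .
\end{equation}
Over $\C$ the map $z\mapsto\Fil^1_z$ is the standard embedding in a projective line. So $u$ is a fractional linear function of $z$ vanishing at $\tau$, and in particular a local coordinate. From $a^*\Fil^1_{az}=\Fil^1_z$ we get
\begin{equation}\label{ua}
u(az)=(a/\bar a)\,u(z)\qquad(a\in K^\times).
\end{equation}
Hence $u$ is a constant multiple of $(z-\tau)/(z-\bar\tau)$.

\section{Special values of $L$-series}

A \emph{parametrization} is a morphism $\varphi:X_U\to E$ over $\Q$ which is invariant under $\hat\Q^\times$ and satisfies $T_\ell\varphi=a_\ell\varphi$ whenever $E$ has good reduction at $\ell$, $\cB$ is split at $\ell$ and $U$ is maximal at $\ell$. Fix an invariant differential $\omega_E\neq0$. Pull $\varphi^*\omega_E$ back along $z\mapsto[z,g]$ and expand it at $\tau$:
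\begin{equation}\label{taylor}
F_g(z)\,dz=\sum_{j\geq1}D^j\varphi(g)\,\frac{u^{j-1}\,du}{(j-1)!}.
\end{equation}
The numbers $D^j\varphi(g)$ are algebraic, and $D^j\varphi(ag)=(\bar a/a)^jD^j\varphi(g)$ for $a\in K^\times$ by \eqref{ua}. By the classical expansion \cite[Proposition 17]{Za}, $D^j\varphi(g)$ equals $(\delta_2^{j-1}F_g)(\tau)$ times a non-zero constant independent of $\varphi$ and $g$.

Choose $c>1$ prime to $p$ such that the prime-to-$p$ part of $(\hat\Z+c\hat\cO_K)^\times$ lies in $U\hat\Z^\times$ and in $\ker\lambda$. Let $K_n$ be the ring class field of conductor $cp^n$. Put $\Gamma_n=\Gal(K_n/K)$ and $\Gamma=\varprojlim\Gamma_n$. Then $\chi$ factors through $\Gamma$. Since $c>1$, the kernel of $\Gamma\to\Gamma_n$ is $(\Z_p+p^n\cO_p)^\times/\Z_p^\times$.

If $\cB$ is split at $p$, identify $\cO_{\cB,p}$ with $\mathrm M_2(\Z_p)$ so that the first basis vector $v_1$ generates $\Z_p^2$ over $\cO_p$. Put $\gamma=\mathrm{diag}(1,p)\in\cB_p^\times$, so that $\gamma^n\Z_p^2=(\Z_p+p^n\cO_p)v_1$. If $\cB$ is ramified at $p$, we only consider $m=0$. In both cases put
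\begin{equation}\label{P}
P(\varphi,\lambda)=\sum_{t\in\Gamma_m}\lambda(t)^{-1}D^j\varphi(t\gamma^m).
\end{equation}
Each term is independent of the id\`ele representing $t$. For $X_0(N)$, under the hypotheses of \cite[Theorem 5.5]{BDP}, the square of \eqref{P} is the algebraic part of $L(E/K,\lambda,1)$ up to a non-zero normalizing factor. In general we need only the following statement.

\begin{proposition}\label{wald}
Suppose that $E$ has good reduction at $p$ and that $L(E/K,\lambda,1)\neq0$. Then $P(\varphi,\lambda)\neq0$ for some $\cB$ split at $p$, some $U$ and some parametrization $\varphi$.
\end{proposition}

\begin{proof}
Let $\Pi$ be the automorphic representation of $E$. We use the theorems of Waldspurger and Tunnell--Saito \cite[Theorems 1.3 and 1.4]{YZZ}. They give a quaternion algebra $\cB\supset K$ such that integration against $\lambda^{-1}$ over the torus is a non-zero functional on the transfer $\Pi^\cB$. This functional is a product of local functionals, each unique up to a scalar. The algebra $\cB$ is split at $p$ because $\Pi_p$ is unramified. It is split at infinity because the weight $2j$ does not occur in the trivial representation of the Hamilton quaternions.

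The functional at infinity is non-zero on the unique line on which $K_\R^\times$ acts by the matching character. That line is spanned by the $(j-1)$-st Shimura--Maass derivative of an extreme weight vector. The functional at $p$ is non-zero on the line fixed by the units of a maximal order meeting $K_p$ in $\Z_p+p^m\cO_p$ \cite[Proposition 2.3]{GP}. That line is spanned by the translate of the spherical vector by $\gamma^m$.

The finite part of $\Pi^\cB$ is spanned by morphisms from the Shimura curves to $E$ \cite[\S3.2]{YZZ}. Such a morphism satisfies the relations defining a parametrization up to locally constant torsion points. These are rational over the field of definition of the components of $X_U$, so a non-zero multiple of the morphism is a parametrization. For the vectors just described, the toric integral is a non-zero multiple of \eqref{P}.
\end{proof}

\section{A reciprocity law on $p$-adic discs}

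In this section $k$ is a complete discretely valued extension of $\Q_p$ with perfect residue field, and $C$ is the completion of $\bar k$. Fix a basis $\zeta$ of $\Z_p(1)$ and put $\bt=\log[\zeta]\in\BdR^+$. Let $\varepsilon$ be the cyclotomic character and put $\psi=\log_p\circ\,\varepsilon$. All cohomology is continuous.

\subsection{Period rings}
Let $R=k\langle u/r\rangle$, where $r\in k^\times$ and $|r|<|p|^{1/(p-1)}$. Let $\bar R$ be the union of the connected finite \'etale $R$-algebras, pointed by a homomorphism $o:\bar R\to\bar k$ above $u=0$. Put $G=\Gal(\bar R/R)$ and $\Delta=\ker(G\to G_k)$. The point $o$ gives a section $G_k\to G$.

The completion $S$ of $\bar R$ for the spectral norm is a perfectoid $C$-algebra. Put $\BB=\BB^+_{\mathrm{dR}}(S)$. The element $\bt$ is not a zero divisor in $\BB$, and it generates the kernel of $\vartheta:\BB\to S$ \cite[\S6]{Sc}. Each $\BB/\bt^i$ is a Banach algebra, with unit ball the image of $W(S^{\flat\circ})$. Evaluation at $o$ extends to $G_k$-equivariant maps $S\to C$ and $\BB\to\BdR^+$, written $x\mapsto x(o)$.

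To \emph{shrink} means to replace $k$ by a finite extension and $r$ by a smaller element, and to pull all data back along the map of pointed covers.

\begin{lemma}\label{shrink}
Let $\Sigma\subset S$ be compact and $\delta>0$. After shrinking, $\|x-x(o)\|<\delta$ for all $x\in\Sigma$.
\end{lemma}

\begin{proof}
Shrinking does not increase norms, so by compactness and density it suffices to treat one $x\in\bar R$. A finite \'etale cover has a section through $o$ over a small disc, after a finite extension of $k$. There $x$ is a convergent power series in $u$, and we decrease $r$.
\end{proof}

Let $\exp(u)^\flat\in S^\flat$ be the system of $p$-power roots of $\exp(u)$ which take the value $1$ at $o$. Put $\tilde u=\log[\exp(u)^\flat]\in\BB$. Then
\[
\vartheta(\tilde u)=u,\qquad \tilde u(o)=0,\qquad \sigma\tilde u=\tilde u+a(\sigma)\bt\quad(\sigma\in G),
\]
where $a:G\to\Z_p$ is the Kummer cocycle. It vanishes on $G_k$. Let $n$ be the largest integer with $|r/p^n|<|p|^{1/(p-1)}$. Then $q=\exp(u/p^n)$ lies in $R$ and is not a $p$-th power in $R\otimes\bar k$. Therefore $a(G)=a(\Delta)=p^n\Z_p$. Note that $n\to\infty$ as we shrink.

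\subsection{Statement}
Let $Z$ be a non-empty profinite set with a continuous action of $G$. A \emph{period function} is a $G$-equivariant map $h:Z\to\BB$, continuous modulo each power of $\bt$, such that
\[
\vartheta(h(\xi))=u\quad\text{and}\quad h_o(\xi):=h(\xi)(o)\in\bt\,(\BdR^+)^\times\qquad\text{for all }\xi\in Z.
\]
Let $T$ be a lattice in a $p$-adic representation $V$ of $G_k$, and let $\iota:\Z_p(1)\to T$ be an equivariant map. Put $d=\iota(\zeta)\otimes\bt^{-1}\in(V\otimes\BdR)^{G_k}$. Write $T[[Z]]$ for the profinite $G$-module of $T$-valued measures on $Z$.

\begin{theorem}\label{local}
Let $h$ be a period function and $\bc\in H^1(G,T[[Z]])$. Suppose that the total mass of $\bc$, in $H^1(G,T)$, is the image under $\iota$ of the Kummer class of some $f\in R$ with $\|f-1\|<1$. Then for every $j\geq1$
\[
\int_Z h_o^{-j}\,d\bc|_{G_k}=\frac{(\log f)^{(j)}(0)}{(j-1)!}\cdot d\,\psi
\qquad\text{in }H^1\bigl(k,V\otimes\bt^{-j}\BdR^+/\BdR^+\bigr),
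\]
where the derivative is taken with respect to $u$.
\end{theorem}

\begin{remark}
As a check, let $Z$ be the set of systems $\xi$ of $p$-power roots of $\exp(u)$ whose $p$-th root is not $1$ at $o$, and let $h(\xi)=\log[\xi]$. A principal Coleman series $g$ over $\Z_p$, viewed as a function near $1$, gives a class $\bc$ with $f=g(e^u)/g(e^{u/p})$. The theorem then recovers the cyclotomic reciprocity law of Bloch and Kato, with its factor $1-p^{-j}$; see \cite[Ch.~II]{Ka}.
\end{remark}

\subsection{A ring of convergent series}\label{ring}
For a real number $\rho>|p|^{n-1}$, consider the Banach algebra
\[
\cA_i(\rho)=\Bigl\{\sum_\nu x_\nu Y^\nu:\ x_\nu\in\BB/\bt^i,\ \|x_\nu\|\rho^\nu\to0\Bigr\}.
\]
We let $G$ act on the coefficients and by $\sigma Y=\varepsilon(\sigma)^{-1}(Y-a(\sigma))$. Then $\bt^{-1}\partial_Y$ commutes with $G$.

The element $\tilde u+\bt Y$ is $G$-invariant, and we denote it again by $u$. The quotient $u/r$ differs by a nilpotent from an element of the image of $W(S^{\flat\circ})$, so it is power bounded. Thus we get a map
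\begin{equation}\label{inv}
(\BdR^+/\bt^i)\langle u/r\rangle\longrightarrow\cA_i(\rho)^\Delta ,
\end{equation}
and $\partial_Y$ acts on its image as $\bt\,d/du$. In particular $R$ maps to $\cA_i(\rho)^G$.

\begin{proposition}\label{acyclic}
Let $\rho>\rho'>|p|^{n-1}$.
\begin{enumerate}
\item The map \eqref{inv} is surjective. Hence $\partial_Y^i$ kills $\cA_i(\rho)^\Delta$.
\item The map $H^1(\Delta,\cA_i(\rho))\to H^1(\Delta,\cA_i(\rho'))$ is zero.
\end{enumerate}
\end{proposition}

\begin{proof}
First let $i=1$, so that the coefficients lie in $S$. Put $R_C=C\langle u/r\rangle$. The function $q$ identifies the disc with a rational subset of the unit circle. Its inverse image in the perfectoid torus is affinoid perfectoid, with ring
\[
R_\infty=\widehat\bigoplus_{b\in\Z[1/p]\cap[0,1)}R_C\,q^b .
\]
Let $\Delta_\infty$ be the kernel of $a$ on $\Delta$. By almost purity \cite[Lemma 4.10]{Sc}, we have $S^{\Delta_\infty}=R_\infty$, and $H^1(\Delta_\infty,S^\circ)$ is killed by $p$. This bound is uniform, so we can apply it coefficient by coefficient. It gives $H^1(\Delta_\infty,\cA_1(\rho))=0$ and $\cA_1(\rho)^{\Delta_\infty}=R_\infty\langle Y/\rho\rangle$.

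It remains to study $\sigma_0-1$ on $R_\infty\langle Y/\rho\rangle$, where $\sigma_0\in\Delta$ satisfies $a(\sigma_0)=p^n$. On $q^bR_C\langle Y/\rho\rangle$ it acts as $\zeta_b\exp(-p^n\partial_Y)-1$. Here $\zeta_b$ is a root of unity of $p$-power order, different from $1$ if $b\neq0$, and
\[
\|p^n\partial_Y\|\leq|p|^n/\rho<|p|\leq|p|^{1/(p-1)}.
\]
For $b\neq0$ we have $|\zeta_b-1|\geq|p|^{1/(p-1)}$. So the operator is invertible, with inverse bounded independently of $b$. For $b=0$ it is the product of $-p^n\partial_Y$ and the invertible operator $\sum_{\nu\geq0}(-p^n\partial_Y)^\nu/(\nu+1)!$. Its kernel is therefore $R_C$. Every series of radius $\rho$ has a primitive of radius $\rho'$, and so lies in the image of the operator at radius $\rho'$. This proves both assertions for $i=1$.

For general $i$ we use the $\Delta$-equivariant exact sequences of Banach spaces
\[
0\longrightarrow\cA_{i-1}(\rho)\overset{\bt}\longrightarrow\cA_i(\rho)\longrightarrow\cA_1(\rho)\longrightarrow0 .
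\]
An invariant element reduces to an element of $R_C$, which lifts to the source of \eqref{inv}. Subtracting the lift gives (1) by induction. For (2), choose $\rho>\rho''>\rho'$. At radius $\rho''$ a given cocycle is cohomologous to one with values in $\bt\cA_{i-1}(\rho'')$. By induction that cocycle is a coboundary at radius $\rho'$.
\end{proof}

\subsection{Proof of Theorem \ref{local}}
Restriction to an open subgroup of $G_k$ is injective on the cohomology group in question, so we may shrink. Put
\[
b(\xi)=(h(\xi)-\tilde u)/\bt\in\BB,\qquad \beta(\xi)=\vartheta(b(\xi))(o)\in C^\times,\qquad\delta=\min_\xi|\beta(\xi)|>0 .
\]
By Lemma \ref{shrink} we may assume that $\|\vartheta(b(\xi))-\beta(\xi)\|<\delta$ for all $\xi$, and that $|p|^{n-1}<\delta$. Choose $\delta>\rho>\rho'>|p|^{n-1}$.

Each $b(\xi)-Y\in\cA_j(\rho)$ now has the form $x(1+y)$, with $x\in\bar k^\times$ and $y$ of spectral radius less than $1$. On the group of such elements, $x(1+y)\mapsto\log_px+\log(1+y)$ is a well defined $G$-equivariant homomorphism. So we get a continuous function
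\[
\Lambda:Z\to\cA_j(\rho),\qquad\Lambda(\xi)=\log(b(\xi)-Y).
\]
The equivariance of $h$ gives $\sigma(b(\xi)-Y)=\varepsilon(\sigma)^{-1}(b(\sigma\xi)-Y)$. Hence
\begin{equation}\label{defect}
\sigma(\Lambda(\xi))=\Lambda(\sigma\xi)-\psi(\sigma).
\end{equation}

Choose a system $f^\flat$ of $p$-power roots of $f$. Represent $\bc$ by a cocycle whose total mass $c_0$ is the image under $\iota$ of the Kummer cocycle of $f^\flat$. The element $\log[f^\flat]-\log f$ of $\cA_{j+1}(\rho)$ is divisible by $\bt$, and $\log f\in R$ is invariant. Therefore
\[
y=\iota(\zeta)\otimes\bt^{-1}\bigl(\log[f^\flat]-\log f\bigr)\in V\otimes\cA_j(\rho)
\]
satisfies $(\sigma-1)y=c_0(\sigma)$. Define two continuous cochains of $G$ with values in $V\otimes\cA_j(\rho)$:
\[
A(\sigma)=\int_Z\Lambda\,d\bc(\sigma),\qquad A'(\sigma)=\psi(\sigma)\,\sigma y .
\]
By \eqref{defect} and the cocycle relation for $\bc$,
\[
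\sigma A(\sigma')-A(\sigma\sigma')+A(\sigma)=-\psi(\sigma)\,\sigma c_0(\sigma').
\]
The same expression for $A'$ equals $-\psi(\sigma)\,\sigma(\sigma'y-y)$, which has the same value. So $A-A'$ is a cocycle.

By Proposition \ref{acyclic}(2), at radius $\rho'$ this cocycle is cohomologous to one vanishing on $\Delta$. As $\Delta$ is normal, the latter takes values in $V\otimes\cA_j(\rho')^\Delta$. By Proposition \ref{acyclic}(1), it is killed by the $G_k$-equivariant map
\[
\Theta:\cA_j(\rho')\longrightarrow\bt^{-j}\BdR^+/\BdR^+,\qquad x\longmapsto\bt^{-j}\bigl(\partial_Y^jx\bigr)\big|_{Y=0}(o).
\]
Thus $\Theta A$ and $\Theta A'$ are cohomologous on $G_k$. Finally, since $\bt\,b(\xi)(o)=h_o(\xi)$,
\[
\Theta\Lambda(\xi)=-(j-1)!\,h_o(\xi)^{-j},\qquad\Theta y=-(\log f)^{(j)}(0)\,d .
\]
The theorem follows.\qed

\section{The dual exponential of Heegner classes}

In this section and the next, $E$ has good ordinary reduction at $p$ and $\cB$ is split at $p$. Put $T=T_pE$. Let $T^+\subset T$ be the Tate module of the formal group $\hat E$, and put $T^-=T/T^+$ and $V^\pm=T^\pm\otimes\Q$.

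\subsection{Definition}\label{classes}
Let a Galois group $G$ act on a profinite set $Z=\varprojlim Z_n$, with the $Z_n$ finite $G$-sets. Let $\mu$ be an equivariant finitely additive function on the compact open subsets of $Z$, with values in $E(\bar K)\otimes\Z_p$ or $E(\bar R)\otimes\Z_p$. The Kummer sequences for $p^n$ give compatible classes in $H^1(G,E[p^n][Z_n])$, hence a class in $H^1(G,T[[Z]])$. We call it the Kummer class of $\mu$. Its formation commutes with specialization, with restriction to stable open and closed subsets, and with taking the total mass.

For $n\geq1$ put
\[
z_n=\alpha^{-n}\bigl(\varphi[\tau,\gamma^n]-\alpha^{-1}\varphi[\tau,\gamma^{n-1}]\bigr)\in E(K_n)\otimes\Z_p .
\]
The sublattices of index $p$ in $\gamma^n\Z_p^2$ are $p\gamma^{n-1}\Z_p^2$ and the $p$ translates of $\gamma^{n+1}\Z_p^2$ by $(\Z_p+p^n\cO_p)^\times$. So $T_p\varphi=a_p\varphi$ shows that $z_{n+1}$ has trace $z_n$. Give the fibre of $\Gamma\to\Gamma_n$ over $t$ the mass $t(z_n)$. Let $\boldsymbol\kappa\in H^1(K,T[[\Gamma]])$ be the resulting Kummer class, and put
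\[
\kappa_\chi=\int_\Gamma\chi^{-1}\,d\boldsymbol\kappa\in H^1\bigl(K,T\otimes\cO_L(\chi^{-1})\bigr).
\]

In every ring class field, the residue fields above $\fp$ lie in $\mathbb F_{p^2}$. So $\#E(\mathbb F_{p^2})\,z_n$ lies in the formal group at all places above $\fp$. It follows that the localization of $\kappa_\chi$ comes from a class
\[
\kappa^+\in H^1(K_p,V^+\otimes\chi^{-1}).
\]
This class is unique, because $V^-\otimes\chi^{-1}$ has no invariants.

\subsection{Periods near a CM point}
Let $k\supset L$ be a sufficiently large finite extension of the completed maximal unramified extension of $\Q_p$, and let $t\in\hat K^\times$. The horizontal sections $\omega,\eta$ converge near $[\tau,t]$. So $u$ identifies a neighbourhood of this point in $X_{U,k}$ with a disc $\operatorname{Sp}R$.

Take $e=\mathrm{diag}(1,0)\in\cB_p$, and let $\TT$ be the $e$-part of the Tate module of the universal surface over $\bar R$. At $o$ it is identified with $t_p\Z_p^2\subset\Q_p^2$. The relative comparison theorem \cite[Theorem 8.8]{Sc} gives a $G$-equivariant pairing
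\[
\TT\times\cL\to\cO\BB_{\mathrm{dR}},\qquad (v,x)\mapsto\textstyle\int_vx,
\]
compatible with filtrations and connections. At $o$ it is the usual period pairing. Put
\[
\varpi=\textstyle\int_{v_1}\omega\big/\int_{v_1}\eta ,
\]
a ratio of periods of the CM surface $A_{\tau,1}$.

\begin{lemma}\label{period}
After shrinking, $h(\Z_pv)=\int_v\omega\big/\int_v\eta$ is a period function on $\mathbb P(\TT)$. For $a\in K_p^\times$, the value of $h_o$ on the line through $av_1$ is $(a/\bar a)\varpi$.
\end{lemma}

\begin{proof}
The elements $\int_v\omega$ and $\int_v\eta$ are horizontal and lie in $\Fil^0$. So they lie in $\BB$, by the Poincar\'e lemma \cite[Corollary 6.13]{Sc}. By \eqref{u}, $\int_v\omega-u\int_v\eta$ lies in $\Fil^1$. Hence $\vartheta(\int_v\omega)=u\,\vartheta(\int_v\eta)$.

At $o$ we have $\int_{av}\omega=a\int_v\omega$ and $\int_{av}\eta=\bar a\int_v\eta$ for $a\in K_p$. If $v\neq0$ and $a\notin\Q_p$, then $v,av$ is a basis, because $K_p$ is a field. The determinant of its period matrix is $(\bar a-a)\int_v\omega\int_v\eta$. This determinant generates $\bt\BdR^+$, as the filtration on $\det\cL$ jumps in degree $1$. Since $\int_v\omega\in\bt\BdR^+$ at $o$, both $\bt^{-1}\int_v\omega$ and $\int_v\eta$ are units there.

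By Lemma \ref{shrink}, after shrinking $\int_v\eta$ is a unit of $\BB$ for every primitive $v$. All the assertions follow.
\end{proof}

\subsection{Proof of Theorem \ref{A}}\label{dualexp}
Put $n=\max(m,1)$, and fix id\`eles $t$ representing $\Gamma_n$. Let $Z_t\subset\mathbb P(\TT)$ be the set of lines congruent to $\Z_pt_pv_1$ modulo $p^n$. After shrinking it is $G$-stable. For $a\in(\Z_p+p^n\cO_p)^\times$, send $ta$ to $\Z_pt_pav_1$. This identifies the fibre of $\Gamma\to\Gamma_n$ over $t$ with $Z_t$, and the identification is $G_k$-equivariant by Shimura's reciprocity law. Lemma \ref{period} gives
\begin{equation}\label{kernel}
\chi^{-1}\cdot\varpi^{-j}=\lambda(t)^{-1}h_o^{-j}\qquad\text{on }Z_t .
\end{equation}
In particular $G_k$ acts on $\varpi^{-j}$ through $\chi^{-1}$. So multiplication by $\varpi^{-j}$ is an equivariant map $L(\chi^{-1})\to\bt^{-j}\BdR^+$.

Choose an isomorphism $\hat E\simeq\hat{\mathbb G}_m$ over the integers of $k$. Let $\iota:\Z_p(1)\simeq T^+$ be the induced map, and let $\Omega_E\,\omega_E$ correspond to the standard differential of $\hat{\mathbb G}_m$. The vector $d_E=\Omega_E\,\iota(\zeta)\otimes\bt^{-1}$ does not depend on the isomorphism. By Tate's computation of $H^i(k,C(\nu))$, the group $H^1(k,V^+\otimes\bt^{-j}\BdR^+)$ is the line $k\,d_E\psi$, and it injects into $H^1(k,V\otimes\bt^{-j}\BdR^+/\BdR^+)$. We define $\exp^*(\kappa_\chi)\in k$ by
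\[
\varpi^{-j}\kappa^+|_{G_k}=\exp^*(\kappa_\chi)\,d_E\,\psi .
\]
By Kato's description \cite[Ch.~II, \S\S1.2 and 1.4]{Ka}, this is the component at the embedding $L\subset k$ of the Bloch--Kato dual exponential, in the basis given by $d_E$ and $\varpi$.

We now extend the Heegner points over the disc around $[\tau,t]$. For a line $\xi\in\mathbb P(\TT)$, the lattice $\xi+p^i\TT$ defines an isogenous surface over $\bar R$. Let $\varphi_i(\xi)\in E(\bar R)$ be its image under $\varphi$. For $i\geq n$, give the set of lines congruent to $\xi$ modulo $p^i$ the mass
\[
\alpha^{-i}\bigl(\varphi_i(\xi)-\alpha^{-1}\varphi_{i-1}(\xi)\bigr).
\]
This is $G$-equivariant, and it is additive by the Hecke relation used in \S\ref{classes}. Let $\bc_t\in H^1(G,T[[Z_t]])$ be its Kummer class. At $o$ the masses specialize to the conjugates of the points $z_i$. Hence $\boldsymbol\kappa|_{G_k}=\sum_t\bc_t|_{G_k}$.

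The total mass on $Z_t$ is
\[
\alpha^{-n}\bigl(\varphi[\,\cdot\,,t\gamma^n]-\alpha^{-1}\varphi[\,\cdot\,,t\gamma^{n-1}]\bigr)\in E(R)\otimes\Z_p .
\]
On a small disc, its product with some positive integer $M_0$ lies in $\hat E$, and so corresponds to a principal unit $f$. By \eqref{taylor},
\[
(\log f)^{(j)}(0)=M_0\,\Omega_E\,\alpha^{-n}\bigl(D^j\varphi(t\gamma^n)-\alpha^{-1}D^j\varphi(t\gamma^{n-1})\bigr).
\]
Apply Theorem \ref{local} to each $M_0\bc_t$ and sum using \eqref{kernel}. We obtain
\begin{equation}\label{sum}
(j-1)!\,\exp^*(\kappa_\chi)=\alpha^{-n}\sum_{t\in\Gamma_n}\lambda(t)^{-1}\bigl(D^j\varphi(t\gamma^n)-\alpha^{-1}D^j\varphi(t\gamma^{n-1})\bigr).
\end{equation}

Suppose $m\geq1$. The function $t\mapsto D^j\varphi(t\gamma^{m-1})$ is invariant under $(\Z_p+p^{m-1}\cO_p)^\times$, and $\lambda$ is not. So the second terms sum to zero, and \eqref{sum} equals $\alpha^{-m}P(\varphi,\lambda)$.

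Suppose $m=0$, and sum first over the kernel of $\Gamma_1\to\Gamma_0$. If $p$ is inert, the translates of $\gamma\Z_p^2$ under this kernel are all $p+1$ sublattices of index $p$. Then \eqref{sum} is $P(\varphi,\lambda)$ times
\[
\alpha^{-1}\bigl(a_p-(p+1)\alpha^{-1}\bigr)=1-\alpha^{-2}.
\]
If $p$ is ramified, the translates are the $p$ sublattices other than $\pi\Z_p^2$. The factor is then
\[
\alpha^{-1}\bigl(a_p-\lambda(\pi)-p\alpha^{-1}\bigr)=1-\lambda(\pi)\alpha^{-1}.
\]
This proves Theorem \ref{A}. We have $\mathcal E_p\neq0$ because $\lambda(\pi)=\pm1$ when $m=0$, while $\alpha$ has complex absolute value $\sqrt p$.\qed

\section{Selmer groups}

We prove Theorem \ref{B}. The descent is Kolyvagin's, as presented in \cite{Gr,Ne}. We give it in full, because our classes do not satisfy the Bloch--Kato condition at $\fp$.

Put $W=V\otimes L(\chi^{-1})$ and $W'=V\otimes L(\chi)$. The Weil pairing $\langle\ ,\ \rangle$ identifies $W'$ with $W^*(1)$. Let $F_\infty\in G_\Q$ be complex conjugation, acting on $V\otimes L$ through $V$. For a cocycle $x$ put $\bar x(g)=F_\infty x(F_\infty gF_\infty)$. This exchanges $H^1(K,W)$ and $H^1(K,W')$, and it preserves $H^1_f$. So it suffices to show that every $s\in H^1_f(K,W')$ is zero.

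By Proposition \ref{wald} and Theorem \ref{A}, we may choose $\varphi$ so that $\kappa=\kappa_\chi$ satisfies $\exp^*(\kappa)\neq0$. Then $\kappa^+$ remains non-zero after tensoring with $\BdR$. So does the localization of $\kappa$, because $V$ is de Rham and $V^+\otimes\BdR$ is therefore a direct summand of $V\otimes\BdR$. Hence
\begin{equation}\label{notf}
\kappa^+\notin H^1_f(K_p,V^+\otimes\chi^{-1}),\qquad\kappa\notin H^1_f(K,W).
\end{equation}

\subsection{Local conditions}
For $v\nmid p$, Frobenius acts on the inertia invariants of $W$ and $W'$ with negative weights. By local duality and the Euler characteristic formula, $H^1(K_v,W)=H^1(K_v,W')=0$.

\begin{lemma}\label{ord}
The localization of $s$ at $\fp$ comes from $H^1(K_p,V^+\otimes\chi)$.
\end{lemma}

\begin{proof}
Let $s^-\in H^1_f(K_p,V^-\otimes\chi)$ be the image of $s$. The character $V^-\otimes\chi$ has Hodge--Tate weights $j$ and $-j$ at the two embeddings of $K_p$. So $H^1_f(K_p,V^-\otimes\chi)$ is a line over $L$. Its annihilator is $H^1_f(K_p,V^+\otimes\chi^{-1})$ \cite[\S3.8]{BK}. By \eqref{notf}, pairing with $\kappa^+$ is injective on this line. The sum of the local pairings of $\kappa$ and $s$ is zero, and only $\fp$ contributes. Thus $s^-=0$.
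\end{proof}

Choose $N$ prime to $p$ and divisible by $c$, such that outside $Np$ the data $E$, $K$, $\cB$ and $s$ are unramified, $U$ is maximal and $\cO_K\subset\cO_\cB$ locally. After multiplying $s$ by a non-zero constant, we may assume three things: $s$ has coefficients in $T\otimes\cO_L(\chi)$; it vanishes locally at the primes dividing $N$; and at $\fp$ it comes from $T^+\otimes\cO_L(\chi)$.

\subsection{Derived classes}
Put $C_0=2\,\#E(\mathbb F_{p^2})$.

\begin{proposition}\label{kol}
Let $M\geq1$, and let $\ell\nmid Np$ be a prime inert in $K$ with $\ell+1\equiv a_\ell\equiv0\pmod{p^M}$. Let $\Fr_\ell\in G_\Q$ be a Frobenius element. Then
\[
C_0\,\bigl\langle\Fr_\ell\kappa(\Fr_\ell^2),\,s(\Fr_\ell^2)\bigr\rangle\equiv0\pmod{p^M},
\]
where $\Fr_\ell$ acts on $T\otimes\cO_L$ through $T$.
\end{proposition}

\begin{proof}
Choose $n\geq1$ such that $\chi$ modulo $p^M$ factors through $\Gamma_n$. The prime $\fl=\ell\cO_K$ splits completely in $K_n$, and $\Fr_\ell^2$ acts trivially on $E[p^M]$. The ring class field $K'_n$ of conductor $c\ell p^n$ is cyclic of degree $\ell+1$ over $K_n$, and totally ramified above $\fl$. Let $\sigma$ generate $\Gal(K_n'/K_n)$.

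Define $z'\in E(K_n')\otimes\Z_p$ in the same way as $z_n$, after translating by $\mathrm{diag}(1,\ell)$ at $\ell$. Then $z'$ has trace $a_\ell z_n$, and $z'\equiv\Fr_\ell z_n$ modulo every prime above $\ell$ \cite[Propositions 4.8 and 4.9]{Ne}. Put
\[
Q=\sum_{i=1}^{\ell}i\,\sigma^iz',\qquad Q'=\frac{\ell+1}{p^M}\,z'-\frac{a_\ell}{p^M}\,z_n .
\]
Then $(\sigma-1)Q=p^MQ'$, and $Q'$ has trace zero. Let $g\mapsto Q'_g$ be the cocycle of $\Gal(K_n'/K_n)$ with $Q'_\sigma=Q'$. Then $g\mapsto(g-1)(Q/p^M)-Q'_g$ defines a class in $H^1(K_n,E[p^M])$, whose restriction to $K_n'$ is the Kummer class of $Q$. By Shapiro's lemma and integration against $\chi^{-1}$, we obtain
\[
\kappa_\ell\in H^1\bigl(K,E[p^M]\otimes\cO_L(\chi^{-1})\bigr).
\]
We compute the local pairings of $\kappa_\ell$ with $s$.

Outside $Np\ell$ both classes are unramified, and at the primes dividing $N$ the class $s$ vanishes. These pairings are zero.

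Above $\fp$, the extension $K_n'/K_n$ has local degree at most $2$, and $\#E(\mathbb F_{p^2})\,Q$ lies in the formal group. So $C_0$ kills the image of $\kappa_\ell$ in the local cohomology of $(T^-/p^M)\otimes\chi^{-1}$. As $s$ comes from $T^+$, the pairing at $\fp$ is killed by $C_0$.

Above $\fl$, evaluate the cocycle on an inertia element lifting $\sigma$, and reduce modulo $\fl$. The result is the reduction of $-Q'$, namely
\[
\Bigl(\frac{a_\ell}{p^M}-\frac{\ell+1}{p^M}\Fr_\ell\Bigr)\tilde z_n .
\]
On the reduced curve $\Fr_\ell^2-1=a_\ell\Fr_\ell-(\ell+1)$. So the Kummer cocycle of $z_n$ takes at $\Fr_\ell^2$ the value
\[
\Bigl(\frac{a_\ell}{p^M}\Fr_\ell-\frac{\ell+1}{p^M}\Bigr)\tilde z_n .
\]
Since $\Fr_\ell^2\tilde z_n=\tilde z_n$, the first value is $\Fr_\ell$ of the second. The same holds for all conjugates of $(z',z_n)$ over $K$. Hence $\kappa_\ell(\sigma)=\Fr_\ell\kappa(\Fr_\ell^2)$. As $s$ is unramified at $\fl$, the pairing there is a unit times $\langle\kappa_\ell(\sigma),s(\Fr_\ell^2)\rangle$.

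The proposition follows, because the local pairings sum to zero.
\end{proof}

\subsection{Proof of Theorem \ref{B}}
Let $H\subset G_K$ be the subgroup which acts trivially on $T$ and lies in $\ker\chi$. It is normal in $G_\Q$.

\begin{lemma}\label{res}
The representations $W$ and $W'$ are absolutely irreducible and not isomorphic. Restriction to $H$ is injective on $H^1(K,W)$ and $H^1(K,W')$.
\end{lemma}

\begin{proof}
The curve $E$ has no complex multiplication by $K$, because the ordinary prime $p$ does not split in $K$. So $\operatorname{End}_K(E)=\Z$, and $V$ is absolutely irreducible over $K$ by Faltings' theorem. The determinants of $W$ and $W'$ differ by $\chi^4\neq1$.

By \cite{Bo}, some $g\in G_K$ acts on $V$ as a homothety of infinite order. Then $gF_\infty gF_\infty$ lies in $\ker\chi$, is central in $G_K/H$, and acts on $W$ and $W'$ by a scalar different from $1$. Hence $H^1(G_K/H,W)=H^1(G_K/H,W')=0$.
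\end{proof}

Let $g\in H$ and $M\geq1$. By Chebotarev's theorem there are primes $\ell$ with $\Fr_\ell$ arbitrarily close to $F_\infty g$ in any given finite quotient of $G_\Q$. For a large enough quotient, such primes satisfy the hypotheses of Proposition \ref{kol}. For each of our cocycles $x$ we have $x((F_\infty g)^2)=x(g)+F_\infty\bar x(g)$. Letting $M$ tend to infinity gives
\begin{equation}\label{quad}
\bigl\langle F_\infty\kappa(g)+\bar\kappa(g),\ s(g)+F_\infty\bar s(g)\bigr\rangle=0\qquad\text{for all }g\in H .
\end{equation}

Suppose $s\neq0$. The class $\bar s$ lies in $H^1_f(K,W)$ and $\kappa$ does not, so they are linearly independent. The same is then true of $\bar\kappa$ and $s$. Consider the homomorphism
\[
(\kappa,\bar s,\bar\kappa,s):H\longrightarrow W^2\oplus W'^2 .
\]
The $L$-span of its image is stable under $G_K$. By Lemma \ref{res}, a proper stable subspace would give a linear relation between $\kappa$ and $\bar s$, or between $\bar\kappa$ and $s$. So the image spans the whole space.

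By \eqref{quad}, the non-zero quadratic form $\langle F_\infty x_1+x_3,\,x_4+F_\infty x_2\rangle$ vanishes on this image. The image is an additive group, so the associated bilinear form vanishes on it, and hence on its span. This contradiction shows that $s=0$.\qed

\section{The $p$-adic $L$-function on Mumford curves}

We prove Theorem \ref{C}. Now $p$ is inert in $K$ and $\cB$ is ramified at $p$. Let $B$ be the definite quaternion algebra which is split at $p$ and agrees with $\cB$ at the other finite places. Let $\mathcal H_p$ be the $p$-adic upper half plane. The Cerednik--Drinfel'd theorem \cite{BC} gives isomorphisms of rigid spaces over $\C_p$
\[
X_U\simeq B^\times\backslash\bigl(\mathcal H_p\times\Z\times\hat\cB^{p,\times}/U^p\bigr),
\]
compatible with the action of $\hat\cB^{p,\times}$ on the tower.

\subsection{Comparison of coordinates}
After conjugating the embedding of $B$ in $\hat\cB^p$, we may assume that the point $[\tau,1]$ of the tower corresponds to a point $[\tau_p,\nu,1]$. If $a\in K^\times$ is a unit at $p$, its prime-to-$p$ part fixes this point. That part therefore belongs to $B^\times$ and fixes $\tau_p$. We obtain an embedding $K\subset B$ whose fixed points are $\tau_p$ and its conjugate $\bar\tau_p$. Put
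\[
w=\frac{z-\tau_p}{z-\bar\tau_p}.
\]

Both $u$ and $w$ are formal coordinates at our point, and the Hecke action of $a$ is linear in each. The two multipliers agree, since both give the action on the tangent line. Thus $w(az)=(a/\bar a)w(z)$, and by continuity this holds for all $a\in K_p^\times$. Write $u$ as a power series in $w$, and take $a$ such that $a/\bar a$ is not a root of unity. Only the linear term can be non-zero, so
\begin{equation}\label{uw}
u=\Omega_p\,w\qquad\text{for some }\Omega_p\in\C_p^\times .
\end{equation}
This is a form of the comparison between $p$-adic and complex Shimura--Maass derivatives studied in \cite{Fr,Lo}.

\subsection{Interpolation}
For $t\in\hat K^{p,\times}$, let $\omega_t$ be the pull-back of $\varphi^*\omega_E$ along $z\mapsto[z,\nu,t]$. It is invariant under a discrete cocompact group. Its annular residues define a bounded measure $\mu_t$ on $\mathbb P^1(\Q_p)$ of total mass zero. Teitelbaum's Poisson formula \cite{Te} states that
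\[
\omega_t=\int_{\mathbb P^1(\Q_p)}\frac{dz}{z-\xi}\,d\mu_t(\xi).
\]
The map $a\mapsto a\cdot\infty$ identifies $\cO_p^\times/\Z_p^\times$ with $\mathbb P^1(\Q_p)$, and $w(a\cdot\infty)=a/\bar a$. Represent $\Gamma_0$ by id\`eles $t$ with $t_p=1$, and define a bounded measure $\theta$ on $\Gamma$ by
\[
\int_\Gamma F\,d\theta=\sum_{t\in\Gamma_0}\int_{\cO_p^\times/\Z_p^\times}F(ta)\,d\mu_t(a\cdot\infty).
\]
Up to normalization this is the measure of \cite{BD} of tame conductor $c$, in the description given in \cite{BDIS}.

Since $\mu_t$ has total mass zero, the Poisson formula keeps its shape in the coordinate $w$. Near $w=0$ it gives
\[
\omega_t=\int\frac{dw}{w-w(\xi)}\,d\mu_t(\xi)=-\sum_{j\geq1}\Bigl(\int w(\xi)^{-j}\,d\mu_t(\xi)\Bigr)w^{j-1}\,dw .
\]
Comparing with \eqref{taylor} by means of \eqref{uw}, we find
\[
\int w^{-j}\,d\mu_t=-\,\Omega_p^{\,j}\,\frac{D^j\varphi(t)}{(j-1)!}.
\]
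Finally, $\lambda$ is unramified at $p$, so $\chi^{-1}(ta)=\lambda(t)^{-1}w(a\cdot\infty)^{-j}$. Summing over $t$ proves Theorem \ref{C}.\qed

\end{document}
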